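\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\sci}{\chi'_{s}}
\newcommand{\fsci}{\chi'_{s,f}}
\DeclareMathOperator{\rk}{rank}

\title[Strong edge coloring via short sweeps]{Strong edge coloring via short sweeps and local occupancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A strong edge coloring partitions the edges of a graph into induced matchings.
Faudree, Gy\'arf\'as, Schelp and Tuza conjectured in 1989 that $\Delta^2$ colors suffice for every bipartite graph of maximum degree $\Delta$. Brualdi and Quinn Massey refined the conjectured bound to $\Delta_A\Delta_B$, the product of the maximum degrees on the two sides.

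We prove both conjectures asymptotically, and we prove their fractional versions exactly.
For arbitrary graphs we show that $(4/3+o(1))\Delta^2$ colors suffice. The constant conjectured by Erd\H os and Ne\v set\v ril is $5/4$, and the best earlier constant known to us is $1.73$.

The proofs resemble an argument of Davies and Tan, who certify local occupancy by a short sequence of single-site updates instead of an equilibrium distribution.
We construct random sequences of edges whose occupancy guarantee holds from every configuration, and we show that any such certificate that is generated locally can be rounded to a coloring with no asymptotic loss.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The local occupancy method derives bounds on independent sets and colorings from an inequality that concerns one neighborhood at a time; see~\cite{DK25} for a survey.
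Building on the locally stationary distributions of Liu, Mohanty, Raghavendra, Rajaraman and Wu~\cite{LMR24}, Davies and Tan~\cite{DT26} recently showed that this inequality need not be checked at equilibrium.
One may instead exhibit a short sequence of single-site updates after which it holds, whatever the starting configuration, and it is enough that it holds on average over several prefixes of the sequence.
They use this to analyze Glauber dynamics on graphs with sparse neighborhoods.
We give an argument of a similar form for a coloring problem in which the relevant neighborhoods are dense and the question is the leading constant.

The \emph{strong chromatic index} $\sci(G)$ is the least number of induced matchings that partition the edges of $G$.
For maximum degree $\Delta$, greedy coloring gives $\sci(G)\le2\Delta^2$.
In 1985, Erd\H os and Ne\v set\v ril conjectured that $\sci(G)\le\frac54\Delta^2$, which is attained by a blow-up of the five-cycle~\cite{Erd88}.
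For bipartite graphs, Faudree, Gy\'arf\'as, Schelp and Tuza~\cite{FGST89} conjectured that $\sci(G)\le\Delta^2$. Brualdi and Quinn Massey~\cite{BQM93} conjectured more precisely that
\begin{equation}\label{eq:bqm}
 \sci(G)\le\Delta_A\Delta_B,
\end{equation}
where $\Delta_A$ and $\Delta_B$ are the maximum degrees in the two parts.
Complete bipartite graphs attain~\eqref{eq:bqm}.

Our main result is that~\eqref{eq:bqm} holds up to a factor $1+o(1)$.
The factor of two in the greedy bound arises because an edge can be blocked through either of its endpoints.
We select a random set of edges and arrange it in a sequence so that, when an edge is reached, it can have been blocked through only one prescribed endpoint.
This property is independent of the colors that the earlier edges received, so the distribution of those colors never has to be understood.

In a general graph both endpoints matter.
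We show that an edge which is often blocked also tends to remain eligible for longer.
The two effects balance exactly once we average over a family of truncations of the sequence, and this gives the bound $(4/3+o(1))\Delta^2$.
We do not remove the error term from~\eqref{eq:bqm}, and we do not reach the constant $5/4$.

\subsection{Notation and main results}\label{subsec:results}

Throughout, $G=(V,E)$ is a finite simple graph with at least one edge and with maximum degree $\Delta$. Logarithms are natural.
For an edge $e=ab$ write $N(e)=N(a)\cup N(b)$, a set that contains $a$ and $b$.
Distinct edges $e,f$ \emph{conflict} if $f$ has an endpoint in $N(e)$, that is, if some endpoint of $e$ is adjacent to some endpoint of $f$.
The induced matchings are the sets of edges with no conflict.
Let
\[
 \sigma=\max_{ab\in E}\bigl(d(a)+d(b)\bigr)
\]
be the \emph{Ore-degree}, so that $\Delta+1\le\sigma\le2\Delta$.
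Then $|N(e)|\le\sigma$, and every edge conflicts with fewer than $\sigma^2$ others.
The \emph{fractional strong chromatic index} $\fsci(G)$ is the least $k$ for which some random induced matching contains each edge with probability at least $1/k$.

A \emph{sweep} is a sequence $S$ of distinct edges, which need not include all of $E$.
For $e\in S$ put
\[
 \rk_S(e)=1+|\{f\in S: f\text{ precedes }e\text{ and conflicts with }e\}|.
\]
The sweep has \emph{width at most $h$} if all its ranks are at most $h$.
A \emph{sweep certificate} consists of positive integers $h_1,\dots,h_m$, random sweeps $S_1,\dots,S_m$ such that $S_i$ always has width at most $h_i$, and a number $\theta>0$ such that
\begin{equation}\label{eq:certificate}
 \sum_{i=1}^m\Pr(e\in S_i)\ge\theta\qquad\text{for every }e\in E.
\end{equation}
For such a certificate we write
\[
 \Gamma=\frac{h_1+\dots+h_m}{\theta},\qquad \bar h=\frac{h_1+\dots+h_m}{m}.
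\]
The certificate is \emph{$r$-local} if each $S_i$ is a function of independent random variables $(\omega_v)_{v\in V}$, and each event $\{e\in S_i\}$ is determined by the variables at vertices within distance $r$ of an endpoint of $e$.

It is easy to see that every certificate gives $\fsci(G)\le\Gamma$ (Lemma~\ref{lem:fractional}).
Our first theorem says that a local certificate bounds $\sci(G)$ by nearly the same quantity.

\begin{theorem}[Transfer]\label{thm:transfer}
Let $r\ge1$ be an integer, and suppose that $G$ has an $r$-local sweep certificate with $\theta\le2$ and $\bar h\le\sigma^2$.
If
\[
 \delta=\left(\frac{r(\log\sigma)^2}{\bar h}\right)^{1/4}
\]
is at most $1/2$, then $\sci(G)\le(1+900\delta)\Gamma$.
\end{theorem}

For bipartite graphs a single random sweep is an optimal certificate.
This gives the asymptotic form of the conjectures in~\cite{FGST89,BQM93}.

\begin{theorem}[Bipartite graphs]\label{thm:bipartite}
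Let $G$ be bipartite, with maximum degrees $\Delta_A$ and $\Delta_B$ in its two parts. As $\Delta=\max\{\Delta_A,\Delta_B\}\to\infty$,
\[
 \sci(G)\le\left(1+O\!\left(\frac{(\log\Delta)^{1/2}}{\Delta^{1/4}}\right)\right)\Delta_A\Delta_B.
\]
In particular, $\sci(G)\le(1+o(1))\Delta^2$.
\end{theorem}

The implicit constant is absolute, and the smaller of $\Delta_A,\Delta_B$ is unrestricted.
For general graphs we use sweeps of all widths up to roughly $\sigma$.

\begin{theorem}[General graphs]\label{thm:general}
As $\sigma\to\infty$, every graph of Ore-degree $\sigma$ satisfies
\[
 \sci(G)\le\left(1+O\!\left(\frac{(\log\sigma)^{1/3}}{\sigma^{1/6}}\right)\right)\frac{\sigma^2}{3}.
\]
In particular, $\sci(G)\le(4/3+o(1))\Delta^2$.
\end{theorem}

The fractional versions have no error term and need no lower bound on the degrees.

\begin{corollary}\label{cor:fractional}
Every graph satisfies $\fsci(G)\le\sigma^2/3\le\frac43\Delta^2$.
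Every bipartite graph satisfies $\fsci(G)\le\Delta_A\Delta_B$.
\end{corollary}

\subsection{Prior work and motivation}

Molloy and Reed~\cite{MR97} were the first to improve the leading constant of the greedy bound, obtaining $1.998\Delta^2$ for large $\Delta$.
The constant was lowered to $1.93$ by Bruhn and Joos~\cite{BJ18}, to $1.835$ by Bonamy, Perrett and Postle~\cite{BPP22}, and to $1.772$ by Hurley, de Joannis de Verclos and Kang~\cite{HJK22}.
More recently, Davey, Hurley, de Joannis de Verclos, Kang and Volec~\cite{DHJKV26} report $1.73$ in general, and constants above $1.6$ for the two bipartite conjectures. Hao, Yang and Yu~\cite{HYY26} report $1.676\Delta_A\Delta_B$.

This line of work shows that neighborhoods in the conflict graph miss a constant proportion of their possible edges, and then applies a coloring theorem for such graphs.
Our argument makes no estimate of this kind.
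For comparison, Reed's conjecture $\chi\le\lceil(\Delta+1+\omega)/2\rceil$, applied to the conflict graph with the best conceivable clique bounds, would give the constants $13/8$ in general and $3/2$ for bipartite graphs.
Theorems~\ref{thm:bipartite} and~\ref{thm:general} go below these values.

The bound~\eqref{eq:bqm} was proved for $\Delta_A=2$ by Nakprasit~\cite{Nak08} and for $\Delta_A=3$ by Huang, Yu and Zhou~\cite{HYZ17}. The latter proof splits the edges into three classes that each use $\Delta_B$ colors.
Faudree et al.~\cite{FGST89} showed that a bipartite graph has an induced matching with at least $|E|/\Delta^2$ edges.
These are the closest antecedents of Section~\ref{sec:bipartite}, where we also use the familiar device from the Caro--Wei bound of selecting the first vertex of a neighborhood in a random order~\cite{AS16}.
For the fractional problem in bipartite graphs, D\k ebski~\cite{Deb17} obtained a constant of about $1.476$.

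Faron and Postle~\cite{FP19} proved that a set of pairwise conflicting edges has size at most $\sigma^2/3$.
Their induction removes the neighborhood of a vertex and keeps track of the degree sum that remains along each edge, and we use the same quantity in Section~\ref{sec:general}.
Corollary~\ref{cor:fractional} extends their bound from cliques to fractional colorings, and Theorem~\ref{thm:general} extends it asymptotically to colorings.

Our argument is similar in form to that of~\cite{DT26}.
A certificate is verified for an explicit sequence of updates from an arbitrary configuration, it is allowed to hold only on average over truncations, and a separate transfer theorem turns it into a global statement.
Their two-sweep lemma also controls a neighborhood through proposals instead of spins. We do the same in deleting the neighbors of every proposed vertex, whether or not the proposal leads to a colored edge.
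Our transfer theorem is proved by random splitting and the local lemma, which are standard tools, where theirs is proved by entropy dissipation.

\subsection{Organization}

Section~\ref{sec:setup} relates sweeps to occupancy probabilities and records the probabilistic tools.
Theorem~\ref{thm:transfer} is proved in Section~\ref{sec:transfer}.
In Section~\ref{sec:bipartite} we construct the certificate for bipartite graphs, and in Section~\ref{sec:general} we construct the averaged certificate for general graphs and deduce Corollary~\ref{cor:fractional}.
Section~\ref{sec:limits} explains why a different choice of widths would not improve our estimate.

\section{Local occupancy and sweeps}\label{sec:setup}

Suppose that $S$ has width at most $h$, and update its edges in order, giving each one a color from $\{1,\dots,h\}$ that is not used on an earlier conflicting edge.
At most $h-1$ colors are excluded at each update, whatever happened before. Hence $S$ can be partitioned into $h$ induced matchings, some possibly empty.
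Note also that deleting edges from a sweep does not increase the rank of any remaining edge.

\begin{lemma}\label{lem:fractional}
If $G$ has a sweep certificate, then $\fsci(G)\le\Gamma$.
\end{lemma}

\begin{proof}
Choose an index $i$ with probability $h_i/\sum_jh_j$, sample $S_i$, and partition it into $h_i$ induced matchings.
Let $M$ be one of these, chosen uniformly. By~\eqref{eq:certificate},
\[
 \Pr(e\in M)=\sum_i\frac{h_i}{\sum_jh_j}\cdot\frac{\Pr(e\in S_i)}{h_i}\ge\frac1\Gamma.\qedhere
\]
\end{proof}

We use the symmetric Lov\'asz local lemma in the following form; see~\cite{AS16}.

\begin{lemma}\label{lem:lll}
Consider finitely many events, each of probability at most $P$ and each determined by a subset of a family of independent random variables.
Suppose that each event shares variables with at most $D-1$ others.
If $3PD\le1$, then with positive probability none of the events occurs.
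\end{lemma}

We also need two Chernoff bounds. If $X$ is a sum of independent indicators, $0<\delta\le1$ and $t\ge0$, then
\begin{align}
 \Pr\bigl(X<(1-\delta)\mu\bigr)&\le\exp(-\delta^2\mu/2)&&\text{when }\E X\ge\mu,\label{eq:lower-tail}\\
 \Pr\bigl(X\ge(1+\delta)\mu+t\bigr)&\le\exp(-\delta t/2)&&\text{when }\E X\le\mu.\label{eq:upper-tail}
\end{align}
The first is standard. For the second, apply Markov's inequality to $(1+\delta)^X$, whose mean is at most $\exp(\delta\mu)$, and use $(1+\delta)\log(1+\delta)\ge\delta$ and $\log(1+\delta)\ge\delta/2$.

\section{Transfer to ordinary strong edge coloring}\label{sec:transfer}

Covering the edges by independent samples of the matching in Lemma~\ref{lem:fractional} would be wasteful, since most edges would be covered many times before the last one was covered at all.
We therefore postpone the coloring.
We first sample enough sweeps to cover each edge about $k$ times, and then let each edge keep just one of its sweeps.
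This divides all widths by about $k$, which pays for the repeated covering.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Write $L=\log\sigma\ge\log2$, and set
\[
 K=\left\lceil\frac{20rL}{\theta\delta^2}\right\rceil,\qquad
 \mu=K\theta,\qquad
 k=\lceil(1-\delta)\mu\rceil,\qquad
 t=\frac{40L}{\delta}.
\]
Since $\delta\le1/2$ and $\theta\le 2$, we have $rL/\delta^2>2\ge\theta$ and $L/\delta>1$. Hence
\begin{equation}\label{eq:parameters}
 \frac{20rL}{\delta^2}\le\mu\le\frac{21rL}{\delta^2},\qquad t+1\le\frac{41L}{\delta}.
\end{equation}
The definition of $\delta$ gives $r=\delta^4\bar h/L^2\le\bar h$ and $rL/\delta^2=\sqrt{r\bar h}\le\sigma^2$. It follows that $k\le\mu+1\le22\sigma^2$.

\smallskip
\emph{Covering the edges.}
Take $K$ copies of each of $S_1,\dots,S_m$, with all $Km$ copies mutually independent.
Let $X_e$ be the number of copies containing $e$. This is a sum of independent indicators, with mean at least $\mu$ by~\eqref{eq:certificate}.
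By~\eqref{eq:lower-tail} and~\eqref{eq:parameters},
\[
 \Pr(X_e<k)\le\exp(-\delta^2\mu/2)\le\sigma^{-10r}.
\]
By locality, the events for $e$ and $f$ share variables only if an endpoint of $f$ is within distance $2r$ of an endpoint of $e$.
There are at most $2(\Delta+1)^{2r}\Delta\le2\sigma^{2r+1}$ such edges $f$, including $e$.
As $6\sigma^{1-8r}\le1$, Lemma~\ref{lem:lll} gives an outcome in which every edge lies in at least $k$ copies.
Fix this outcome, and delete edges from copies until every edge lies in exactly $k$ of them.
Each copy of $S_i$ still has width at most $h_i$.

\smallskip
\emph{Reducing the widths.}
Let every edge choose one of its $k$ copies, uniformly and independently.
For a copy $S$ of $S_i$ and an edge $e\in S$, let $Y_{e,S}$ count the edges that precede $e$ in $S$, conflict with $e$, and choose $S$.
This is a sum of independent indicators with mean at most $h_i/k$. By~\eqref{eq:upper-tail},
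\[
 \Pr\bigl(Y_{e,S}\ge(1+\delta)h_i/k+t\bigr)\le\sigma^{-20}.
\]
This event is determined by the choices of fewer than $\sigma^2$ edges.
The choice of an edge $f$ is involved only in events indexed by an edge conflicting with $f$, so in at most $\sigma^2k$ events.
We may therefore apply Lemma~\ref{lem:lll} with $D=\sigma^4k+1\le23\sigma^6$, and we obtain choices for which none of these events occurs.

\smallskip
\emph{Coloring.}
The edges that chose a given copy of $S_i$ form a sweep in which every rank is at most $(1+\delta)h_i/k+t+1$.
These sweeps partition $E$. Coloring each of them with its own set of colors gives
\[
 \sci(G)\le(1+\delta)\frac Kk\sum_{i=1}^mh_i+Km(t+1).
\]
Since $K/k\le1/((1-\delta)\theta)$, the first term is at most $\frac{1+\delta}{1-\delta}\Gamma\le(1+4\delta)\Gamma$.
Since $Km=\mu\Gamma/\bar h$, the bounds~\eqref{eq:parameters} show that the second term is at most
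\[
 21\cdot41\cdot\frac{rL^2}{\delta^3\bar h}\,\Gamma=861\,\delta\,\Gamma.
\]
Adding the two estimates completes the proof.
\end{proof}

\section{One sweep for bipartite graphs}\label{sec:bipartite}

\begin{lemma}\label{lem:bipartite}
A bipartite graph with parts $A,B$ has a $1$-local sweep certificate with $m=1$, $h_1=\Delta_B$ and $\theta=1/\Delta_A$.
\end{lemma}

\begin{proof}
Give the vertices of $B$ independent labels, uniform on $[0,1]$, and let $\preceq$ order $B$ by label, with ties broken by a fixed order.
For every nonisolated $a\in A$, select the edge from $a$ to its first neighbor under $\preceq$.
Let $S$ list the selected edges in the order of their endpoints in $B$, with edges at the same endpoint listed arbitrarily.
An edge $ab$ with $a\in A$ belongs to $S$ with probability $1/d(a)\ge1/\Delta_A$, and this event depends only on the labels in $N(a)$.

To bound the width, let $a'b'$ precede $ab$ in $S$ and conflict with it, where $a,a'\in A$.
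Then $b'\preceq b$. Since $G$ is bipartite, either $a'\in N(b)$ or $b'\in N(a)$.
In the second case $b\preceq b'$, because $b$ is the first neighbor of $a$. Thus $b'=b$, and again $a'\in N(b)$.
Each vertex of $A$ lies in at most one edge of $S$, so the earlier edges conflicting with $ab$ correspond to distinct vertices of $N(b)\setminus\{a\}$.
Hence $\rk_S(ab)\le d(b)\le\Delta_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}]
Name the parts so that $\Delta_B=\Delta$.
The certificate of Lemma~\ref{lem:bipartite} has $\Gamma=\Delta_A\Delta_B$, $\bar h=\Delta$, $\theta\le1$ and $r=1$.
As $\sigma\le2\Delta$, for large $\Delta$ we may apply Theorem~\ref{thm:transfer}, with $\delta\le(\log2\Delta)^{1/2}\Delta^{-1/4}$.
\end{proof}

\section{Averaged sweeps for general graphs}\label{sec:general}

In Section~\ref{sec:bipartite}, each vertex of $B$ in turn collects the edges to those of its neighbors that have not yet been used.
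We now let any vertex play this role, provided that it has not been deleted.
The procedure runs in a limited number of parallel rounds, which makes it local.

Fix $0<\epsilon\le1/2$ and set
\begin{equation}\label{eq:general-parameters}
 p=\frac\epsilon\sigma,\qquad R=\lceil\epsilon^{-2}\rceil,\qquad H=\sigma+\lceil2\epsilon\sigma\rceil.
\end{equation}
Each vertex $v$ has $R$ Bernoulli-$p$ coins, one for each round, and a label $\xi_v$ that is uniform on $[0,1]$. All these variables are independent.
Start with $U_0=V$. In round $i=1,\dots,R$, let $Z_i$ consist of the vertices of $U_{i-1}$ whose $i$th coin is $1$, and put
\[
 U_i=U_{i-1}\setminus\bigl(Z_i\cup N(Z_i)\bigr).
\]
An edge $e=ab$ is \emph{live} in round $i$ if $a,b\in U_{i-1}$.
A live edge is \emph{destroyed} in round $i$ if $Z_i\cap N(e)\ne\emptyset$, which happens exactly when $\{a,b\}\not\subseteq U_i$.
It is \emph{captured} in round $i$, with \emph{center} $b$ and \emph{leaf} $a$, if
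\[
 Z_i\cap N(e)=\{b\}.
\]
Either endpoint may be the center. A captured edge is destroyed, so it is captured only once.

Fix an order on $V$.
Let $S$ list the captured edges by round, within a round by center, and for a given center by increasing label of the leaf, with ties broken by the fixed order.
The first lemma identifies the edges that contribute to a rank.

\begin{lemma}\label{lem:leaves}
Distinct captured edges have distinct leaves.
Suppose that $e=ab$ is captured in round $i$ with center $b$, and that $f$ precedes $e$ in $S$ and conflicts with $e$.
Then the leaf $a'$ of $f$ lies in $N(e)\setminus\{a\}$, and one of the following holds:
\begin{enumerate}[\upshape(i)]
 \item $a'\notin U_{i-1}$;
 \item $a'\in N(b)\cap U_{i-1}$ and $\xi_{a'}\le\xi_a$;
 \item $a'$ has a neighbor in $Z_i\setminus N(e)$.
\end{enumerate}
In particular, $\rk_S(e)\le\sigma$.
\end{lemma}

\begin{proof}
A vertex can be a leaf only in the round $j$ in which it is deleted, and the center is then its unique neighbor in $Z_j$. This proves the first statement, and shows that $a'\ne a$.

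Let $f$ be captured in round $j\le i$ with center $b'\in Z_j$.
If $j<i$, then $a,b\in U_j$, so $b'\notin N(e)$. The conflict therefore forces $a'\in N(e)$. As $a'\notin U_j\supseteq U_{i-1}$, we have~(i).
If $j=i$ and $b'\in N(e)$, then $b'=b$ because $Z_i\cap N(e)=\{b\}$, and the order of $S$ gives~(ii).
If $j=i$ and $b'\notin N(e)$, then the conflict forces $a'\in N(e)$, and $b'$ is a neighbor of $a'$ as in~(iii).
Finally, $\rk_S(e)\le1+|N(e)\setminus\{a\}|\le\sigma$.
\end{proof}

For $h=1,\dots,H$, let $S_h$ be the subsequence of $S$ formed by the edges with $\rk_S(e)\le h$.
Then $S_h$ has width at most $h$.
Define the \emph{score} of $e$ in round $i$ by
\[
 W_i(e)=\begin{cases}H+1-\rk_S(e)&\text{if $e$ is captured in round $i$},\\0&\text{otherwise}.\end{cases}
\]
Every rank is at most $\sigma\le H$, so
\begin{equation}\label{eq:score-sum}
 \sum_{h=1}^H\Pr(e\in S_h)=\sum_{i=1}^R\E W_i(e).
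\end{equation}

The next lemma is our local occupancy inequality.
If few vertices of $N(e)$ remain, then the rank of $e$ may be large and its score small, but $e$ is also unlikely to be destroyed.
The lemma compares these two effects after a single round, from an arbitrary configuration.

\begin{lemma}\label{lem:occupancy}
Condition on any outcome of the coins in rounds $1,\dots,i-1$ for which $e$ is live in round $i$. Then
\begin{equation}\label{eq:occupancy}
 \E W_i(e)\ge(1-\epsilon)\left(\frac32\Pr(e\text{ is destroyed in round }i)+2\epsilon^2\right).
\end{equation}
\end{lemma}

\begin{proof}
Write $e=ab$ and $U=U_{i-1}$, and put $x=|N(a)\cap U|$ and $y=|N(b)\cap U|$.
The set $U$ is fixed by the conditioning, which involves neither the labels nor the coins of round $i$.
A union bound gives
\begin{equation}\label{eq:destroyed}
 \Pr(e\text{ is destroyed in round }i)\le p(x+y).
\end{equation}
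The event $\mathcal C_b$ that $e$ is captured in round $i$ with center $b$ has probability
\[
 \Pr(\mathcal C_b)=p(1-p)^{|N(e)\cap U|-1}\ge p(1-p\sigma)=(1-\epsilon)p.
\]
It is determined by the $i$th coins in $N(e)$, so it is independent of the labels and of the $i$th coins outside $N(e)$.

Condition on $\mathcal C_b$, and count the vertices of $N(e)\setminus\{a\}$ of each type in Lemma~\ref{lem:leaves}.
The number of type~(i) is at most
\[
 (d(a)-x)+(d(b)-y)\le\sigma-x-y.
\]
The expected number of type~(ii) is $(y-1)/2\le y/2$, by symmetry of the labels.
Each vertex of $N(e)$ has type~(iii) with probability at most $\Delta p\le\epsilon$, so the expected number of this type is at most $\epsilon\sigma$.
Since the leaves are distinct,
\[
 \E\bigl[\rk_S(e)\mid\mathcal C_b\bigr]\le1+\sigma-x-\frac y2+\epsilon\sigma.
\]
As $H\ge\sigma+2\epsilon\sigma$, this gives
\[
 \E\bigl[W_i(e)\mid\mathcal C_b\bigr]\ge x+\frac y2+\epsilon\sigma.
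\]
The same bound, with $x$ and $y$ exchanged, holds for the disjoint event that $e$ is captured with center $a$.
Adding the two contributions and using $p\sigma=\epsilon$, we obtain
\[
 \E W_i(e)\ge(1-\epsilon)p\left(\frac32(x+y)+2\epsilon\sigma\right)
 =(1-\epsilon)\left(\frac32p(x+y)+2\epsilon^2\right).
\]
Now apply~\eqref{eq:destroyed}.
\end{proof}

\begin{proposition}\label{prop:general}
The sweeps $S_1,\dots,S_H$, with widths at most $1,\dots,H$, form an $(R+2)$-local certificate with $\theta=\frac32(1-\epsilon)$.
\end{proposition}

\begin{proof}
Fix an edge $e$, and let $q_i$ be the probability that both its endpoints lie in $U_i$. Thus $1=q_0\ge q_1\ge\dots\ge q_R$.
Averaging~\eqref{eq:occupancy} over the earlier rounds gives
\[
 \E W_i(e)\ge(1-\epsilon)\left(\frac32(q_{i-1}-q_i)+2\epsilon^2q_{i-1}\right).
\]
Sum over $i$, and use~\eqref{eq:score-sum} and $\epsilon^2R\ge1$, to get
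\[
 \sum_{h=1}^H\Pr(e\in S_h)\ge(1-\epsilon)\left(\frac32(1-q_R)+2q_R\right)\ge\frac32(1-\epsilon).
\]

For locality, let $\omega_v$ consist of the coins and the label of $v$.
By induction on $i$, the event $\{v\in Z_i\}$ is determined by the variables within distance $i-1$ of $v$, and $\{v\in U_i\}$ by those within distance $i$.
Hence the variables within distance $R$ of the endpoints of an edge $f$ determine whether $f$ is captured, and if so its round, its center and the label of its leaf.
These data also determine the relative order of any two captured edges.
Both endpoints of an edge conflicting with $e$ lie within distance $2$ of an endpoint of $e$.
So the variables within distance $R+2$ of the endpoints of $e$ determine whether $e\in S_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\sigma$ be large and take $\epsilon=\sigma^{-1/6}(\log\sigma)^{1/3}$.
The certificate of Proposition~\ref{prop:general} has $\theta\le2$ and
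\[
 \Gamma=\frac{H(H+1)}{3(1-\epsilon)}=\bigl(1+O(\epsilon)\bigr)\frac{\sigma^2}{3},\qquad
 \frac\sigma2\le\bar h=\frac{H+1}2\le\sigma^2,\qquad r=O(\epsilon^{-2}).
\]
The parameter $\delta$ in Theorem~\ref{thm:transfer} is therefore
\[
 O\!\left(\epsilon^{-1/2}\sigma^{-1/4}(\log\sigma)^{1/2}\right)=O(\epsilon),
\]
and that theorem gives $\sci(G)\le(1+O(\epsilon))\sigma^2/3$.
The last assertion follows from $\Delta<\sigma\le2\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fractional}]
The bipartite statement follows from Lemmas~\ref{lem:fractional} and~\ref{lem:bipartite}.
For the general statement, form $G_n$ by replacing each vertex of $G$ with an independent set of size $n$ and each edge with a copy of $K_{n,n}$.
The Ore-degree of $G_n$ is $n\sigma$.
Two distinct edges of $G_n$ conflict whenever they lie over the same edge of $G$ or over conflicting edges.
In an optimal strong edge coloring of $G_n$, each color class therefore projects to an induced matching of $G$, and each edge of $G$ lies in the projections of $n^2$ classes.
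Choosing a class uniformly shows that $\fsci(G)\le\sci(G_n)/n^2$.
Let $n\to\infty$ and apply Theorem~\ref{thm:general}.
\end{proof}

\section{Choice of widths and the constant \texorpdfstring{$4/3$}{4/3}}\label{sec:limits}

The certificate in Section~\ref{sec:general} uses every width once, and it is natural to ask whether other multiplicities would do better.
The following calculation shows that they would not, as long as ranks are estimated as in Lemma~\ref{lem:occupancy}.
It concerns that estimate only and is not a lower bound for any graph.

Take $\sigma=2\Delta$, measure ranks and widths in units of $\Delta$, and discard the lower-order terms.
For a live edge with $x=y=z\Delta$, our upper bound on the rank is uniformly distributed on $[2-2z,2-z]$.
It admits the edge to the sweep of width $h$ with probability
\[
 \varphi_z(h)=\frac1z\min\bigl\{z,\max\{0,h-2+2z\}\bigr\}.
\]
If the widths are used with multiplicities given by a measure $\Delta\cdot\nu$, then the occupancy inequality with $\theta=1$ reads $\int\varphi_z\,d\nu\ge z$, and the resulting bound is $\Gamma=\Delta^2\int h\,d\nu$.

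\begin{proposition}\label{prop:limits}
If a measure $\nu$ on $[0,2]$ satisfies $\int\varphi_z\,d\nu\ge z$ for all $z\in(0,1]$, then $\int h\,d\nu\ge4/3$.
Equality holds when $\nu$ is $2/3$ times Lebesgue measure.
\end{proposition}

\begin{proof}
The quantity $z\varphi_z(h)$ is the length of $[0,h]\cap[2-2z,2-z]$.
The intervals $[2-2z,2-z]$ with $z=1,\frac12,\frac14,\dots$ tile $[0,2)$, so $h=\sum_{j\ge0}2^{-j}\varphi_{2^{-j}}(h)$ for $h\in[0,2]$.
Integrating gives
\[
 \int h\,d\nu\ge\sum_{j\ge0}4^{-j}=\frac43.
\]
The last assertion follows from $\int_0^2\varphi_z(h)\,dh=3z/2$ and $\int_0^2h\,dh=2$.
\end{proof}

When centers are chosen one at a time in a balanced blow-up of the five-cycle, a live edge has $z=1$ or $z=1/2$. The corresponding two terms of the series sum to $5/4$.
The gap between Theorem~\ref{thm:general} and the Erd\H os--Ne\v set\v ril conjecture is the remaining sum $\frac1{16}+\frac1{64}+\cdots$, which comes from edges that have lost more than half of their neighborhood.

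\appendix
\section{AI methodology}

The arguments and text of this paper were produced by an AI system and have not been independently refereed.
The only external results used in the proofs are Lemma~\ref{lem:lll} and the Chernoff bound~\eqref{eq:lower-tail}. The bounds quoted from other work serve only for comparison.

\end{document}
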